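\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ki}{\mathcal K^\infty}
\newcommand{\NK}{(\mathcal N_K)}
\newcommand{\NT}{(\mathcal N_{K,\tau})}

\title{\bf The Nirenberg problem on high dimensional spheres:\\ Blow up without energy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} We describe all blowing up solutions of the Nirenberg problem and of its subcritical approximation on $\Sn$, $n\ge5$, when the curvature is a Morse function whose Laplacian does not vanish at its critical points. No energy bound is assumed. A blow up point carries either one bubble or, if $n\ge7$, a tower of unboundedly many bubbles with explicit rates. In particular the energy is bounded exactly when the limit is bounded. For $n\ge7$ we show that towers occur, and that the Nirenberg problem has infinitely many solutions, for a set of curvatures which is open in $C^2$ and dense in $C^1$. We also find the sharp growth of the energy, of order $\log\log(1/\tau)$ in the defect $\tau$ of the exponent, and the threshold for residual mass in dimension six.

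\section{Introduction and main results}

Let $K$ be a positive function on the round sphere $(\Sn,g_0)$. The Nirenberg problem asks whether $K$ is the scalar curvature of a metric conformal to $g_0$. Up to a constant factor in $K$, this is the case $\tau=0$, denoted by $\NK$, of the equation
$$\NT\qquad Lu:=-\Delta u+\frac{n(n-2)}4u=Ku^{p-\tau},\quad u>0\ \text{ on }\Sn,\qquad p:=\frac{n+2}{n-2}.$$
There are obstructions to solving $\NK$ \cite{KW}. For existence results we refer to \cite{BC,BCCH,CGY,Li,SZ}.

The solutions are the positive critical points of $\frac12\|u\|^2-\frac1{p+1-\tau}\int K|u|^{p+1-\tau}$, where $\|u\|^2:=\int uLu$ will be called the energy. As $\tau\to0$, compactness can be lost through the bubbles
$$\de_{a,\la}(x):=\frac{(n(n-2))^{m/2}\,\la^m}{\big(2+(\la^2-1)(1-\cos d(x,a))\big)^m},\qquad m:=\frac{n-2}2 .$$
They solve $L\de=\de^p$ and all have the same energy $S_n$. We work under the generic condition
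$$(H)\qquad 0<K\in C^2(\Sn)\text{ has only non-degenerate critical points, and }\Delta K\ne0\text{ at each of them},$$
and we put $\Ki:=\{y:\nabla K(y)=0,\ \Delta K(y)<0\}$.

For $n=3,4$ every blow up point carries a single bubble, and the energy bound is a consequence of the analysis \cite{CGY,Li,SZ}. For the critical equation in higher dimensions, Chen and Lin used moving planes to prove spherical Harnack inequalities and, for $n=5,6$, energy bounds \cite{CL1,CL2,CL4}. For $n\ge7$ they found rotationally symmetric curvatures having solutions of unbounded energy \cite{CL3}; see also \cite{CL5,WY}. Such examples cannot satisfy $(H)$, since a rotationally symmetric Morse function is monotone along meridians and is then excluded by \cite{KW}. For $\tau>0$ and $n\ge5$, Malchiodi and Mayer \cite{MM1,MM2} described, on general manifolds, the solutions with \emph{bounded energy} and zero weak limit. Ahmedou, Ben Ayed and El Mehdi \cite[Theorem 1.1]{ABE1} treated solutions with \emph{bounded energy} and non-zero weak limit, for $n\ge7$ and $K\in C^3$. In both cases the blow up points belong to $\Ki$ and carry one bubble each, with $\la\asymp\tau^{-1/2}$.

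Our main result makes no assumption on the energy or on the limit. Set
$$\Lambda:=-\frac{8\,\Delta K}{(n-2)^2K},\qquad \kappa:=\frac{4\,\Gamma(n)}{(n-2)\Gamma(n/2)^2},\qquad \gamma:=\frac{n-2}{n-6}\quad(n\ge7).$$

\begin{thm}\label{main}
Let $n\ge5$, let $K$ satisfy $(H)$, and let $u_k$ solve $(\mathcal N_{K,\tau_k})$ with $0\le\tau_k\to0$. Along a subsequence, $u_k\to\om\ge0$ in $C^2_{loc}(\Sn\setminus\mathcal S)$ for some $\mathcal S\subset\Ki$, and the following holds at each $y\in\mathcal S$. There are a fixed ball $B$ centered at $y$, integers $N=N_k(y)\ge1$ and rates $1<\la_1<\dots<\la_N$, depending on $k$ and $y$, such that $\la_N\to\infty$, $\tau_k\la_N^2\le C$ and
\begin{equation}\label{two}
C^{-1}\sum_{j=1}^N\de_{y,\la_j}\le u_k\le C\Big(1+\sum_{j=1}^N\de_{y,\la_j}\Big)\quad\text{in }B .
\end{equation}
For any indices $j=j_k$ with $\la_j\to\infty$ and any $R>1$,
\begin{equation}\label{prof}
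u_k/\de_{y,\la_j}\to K(y)^{-m/2}\quad\text{uniformly on }\{R^{-1}\le\la_j\,d(x,y)\le R\}.
\end{equation}
Moreover, one of the following alternatives occurs.
\begin{enumerate}
\item[i)] $N=1$, $\om$ extends across $y$ as a $C^2$ solution, and
$$\tau_k\la_1^2\to\Lambda(y)\ \text{ if }n\ne6,\qquad \tau_k\la_1^2\to\Lambda(y)-5K(y)\om(y)\ \text{ if }n=6 .$$
If $n=5$, then $\om\equiv0$.
\item[ii)] $n\ge7$, $N\to\infty$, $\la_j$ has a finite limit for each fixed $j$, and $\int_B\om^{p+1}=\infty$. For any indices $j=j_k\to\infty$ with $j\le N$,
\begin{equation}\label{rate}
\kappa\,(\la_{j-1}/\la_j)^m+\tau_k=(\Lambda(y)+o(1))\,\la_j^{-2}.
\end{equation}
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Along this subsequence, the energy is bounded if and only if $\om$ is bounded. This is the case if $n=5$ or $6$, if $\om\equiv0$, or if the Morse indices of the $u_k$ are bounded. Then i) holds at every $y\in\mathcal S$ and
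\begin{equation}\label{H1}
\Big\|u_k-\om-\sum_{y\in\mathcal S}K(y)^{-m/2}\de_{y,\la_1(y)}\Big\|\to0 .
\end{equation}
\end{cor}

Thus the description in \cite[Theorem 1.1]{ABE1} holds for $K\in C^2$ as soon as the limit is a regular solution. We do not reprove the Morse index formula given there; it now applies without assuming an energy bound. On the sphere, the energy hypothesis of \cite{MM1} can simply be deleted. It was expected in \cite[Remark 1.2(d)]{MM1} that a Morse index bound could replace it.

The proof follows Bahri \cite{Ba} and \cite{ABE1} in testing the equation against the derivatives of a bubble. The new point is that we do this in $L^1$ rather than in $H^1$. Seen from one bubble, the rest of the solution acts as a positive measure, and all errors are small compared with the mass of this measure, however large the energy is. We combine this with the usual selection of blow up points \cite{Li,SZ} and with the cylindrical analysis of \cite{CGS}.

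The next theorem shows that alternative ii) cannot be discarded in any dimension $n\ge7$.

\begin{thm}\label{exist}
Let $n\ge7$, $\ell\ge2$, and let $y_1^0,\dots,y_\ell^0$ be distinct non-degenerate critical points of $h_0\in C^2(\Sn)$ with $\Delta h_0(y_i^0)<0$. Let $0<K_0\in C^2(\Sn)$ be constant near each $y_i^0$. There are $\varrho_0,C_*>0$ with the following property. Let
$$K=K_0+\varrho h,\qquad 0<\varrho<\varrho_0,\qquad \|h-h_0\|_{C^2}<\varrho_0,$$
and let $y_i$ be the critical point of $h$ near $y_i^0$. For all integers $N_1,\dots,N_\ell\ge1$ and all $\tau$ with $0\le\tau\le\varrho^{\,C_*\gamma^{\max N_i}}$, problem $\NT$ has a solution with
$$u\asymp\sum_{i=1}^\ell\sum_{j=1}^{N_i}\de_{y_i,\la_{ij}},\qquad \la_{i1}^{n-4}\asymp\varrho^{-1},\qquad \la_{i,j+1}^{n-6}\asymp\varrho^{-2}\la_{ij}^{n-2},\qquad \|u\|^2\asymp\sum_iN_i .$$
The implied constants depend only on $K_0$, $h_0$ and the $y_i^0$.
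\end{thm}

\begin{cor}\label{dense}
For $n\ge7$, the set of $K$ for which $\NK$ has infinitely many solutions, with unbounded energy, contains a set which is open in $C^2$ and $C^1$-dense among positive functions. In particular it contains functions satisfying $(H)$.
\end{cor}

For comparison, \cite{ABE2} obtains any prescribed finite number of solutions under a pinching condition which depends on that number. For $K=1+\varrho h$, Theorem \ref{exist} gives infinitely many at a fixed $\varrho$. Solutions with two bubbles at distinct points, which form the base of our towers when $\ell=2$, appear in \cite{CNY}. The reduction in weighted sup norms with an unbounded number of bubbles is in the spirit of \cite{WY}, but we use no symmetry. A $C^1$-density result for singular solutions is in \cite{Ta}.

The two theorems together give the optimal substitute for the energy bound. Let $\mathcal E_K(\tau)$ be the supremum of $\|u\|^2$ over the solutions of $\NT$.

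\begin{thm}\label{energy}
Let $n\ge7$ and let $K$ satisfy $(H)$. Then
$$\limsup_{\tau\to0^+}\frac{\mathcal E_K(\tau)}{\log\log(1/\tau)}\le\frac{S_n}{\log\gamma}\sum_{y\in\Ki}K(y)^{-m}.$$
If $K=1+\varrho h$ with $h$ fixed, $\#\Ki\ge2$ and $\varrho>0$ small, then the limit exists and equality holds.
\end{thm}

We do not determine, for a general $K$ satisfying $(H)$, whether alternative ii) occurs.

Finally, when $n=6$, alternative i) requires $-\Delta K(y)\ge10K(y)^2\om(y)$. This threshold is sharp.

\begin{thm}\label{six}
Let $n=6$, $0<K\in C^2(\mathbb S^6)$, and let $\om$ be a non-degenerate solution of $\NK$. Let $y_1,\dots,y_\ell$ be distinct non-degenerate critical points of $K$ with $-\Delta K(y_i)>10K(y_i)^2\om(y_i)$. Then for small $\tau>0$ there are solutions of $\NT$ which, as $\tau\to0$, develop one bubble at each $y_i$ and converge to $\om$ elsewhere.
\end{thm}

Section 2 introduces the parametrization near a bubble and Section 3 derives the balancing conditions. Theorem \ref{main}, Corollary \ref{cor} and the inequality in Theorem \ref{energy} are proved in Section 4. The constructions are in Section 5, and the appendix contains the estimates on bubbles.

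\section{Parametrization near a bubble}

We work with sequences, usually omit the index $k$, and pass to subsequences freely. We write $q:=p-\tau$, $c_n:=n(n-2)/4$, and $\bar c:=c_n^{m/2}$ for the constant bubble. The normalized volume is $d\sigma$, and $\|\cdot\|_t$ is the norm of $L^t(d\sigma)$. Integrals over $\Sn$ without $d\sigma$ refer to the Riemannian volume. We denote by $x$ the position vector of $\Sn\subset\R^{n+1}$; its components span the kernel of $\Delta+n$.

For $\xi=(a,\la)$ with $\la\ge1$, and $z\in T_a\Sn$, set
$$\pi_a(z):=\frac{2z+(1-|z|^2)a}{1+|z|^2},\qquad \phi_\xi(\pi_a(z)):=\pi_a(z/\la),\qquad T_\xi u:=(u/\de_\xi)\circ\phi_\xi .$$
Since $\phi_\xi^*(\de_\xi^{2/m}g_0)=c_ng_0$, we have
\begin{equation}\label{cov}
L(T_\xi u)=c_n(\de_\xi^{-p}Lu)\circ\phi_\xi,\qquad \int g\circ\phi_\xi\,d\sigma=\frac1{S_n}\int g\,\de_\xi^{p+1},
\end{equation}
and $\bar c\,T_\xi$ permutes the bubbles. Define $\al=\al_\xi$ by $\al^{q-1}K(a)=(\bar c\la^m)^\tau$. If $u$ solves $\NT$, then $v:=\al^{-1}T_\xi u$ solves
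\begin{equation}\label{H}
Lv=c_nHv^q,\qquad H(\pi_a(z)):=\frac{K(\pi_a(z/\la))}{K(a)}\Big(\frac{1+|z|^2}{1+|z|^2/\la^2}\Big)^{m\tau}.
\end{equation}
We call a sequence $\xi$ a \emph{profile} of $u$ if $\la\to\infty$ and $v\to1$ in measure. The profile is \emph{centered} if $\int v\,x\,d\sigma=0$.

\begin{lem}\label{center}
If $(a,\la)$ is a profile of a sequence of solutions, there is a centered profile $(a',\la')$ with $\la'/\la\to1$ and $\la\,d(a,a')\to0$.
\end{lem}

\begin{proof}
Integrating \eqref{H} gives $\int v\,d\sigma\ge c\int v^qd\sigma$. Hence $v$ is bounded in $L^q$, and $v\to1$ in $L^1$. The bubbles are the functions $\de^\eta:=\bar c(\sqrt{1+|\eta|^2}-\eta\cdot x)^{-m}$, $\eta\in\R^{n+1}$. The functions $\eta\mapsto\int v(\de^\eta)^p$ converge locally uniformly to $\int(\de^\eta)^p$, which has a strict maximum at $\eta=0$ by H\"older's inequality. So they have local maxima at points $\eta_k\to0$. Define $\xi'=(a',\la')$ by $\bar c\,T_\xi\de_{\xi'}=\de^{\eta_k}$. Then $\de_{\xi'}/\de_\xi\to1$ uniformly. This gives the two limits and shows that $\xi'$ is a profile. By \eqref{cov}, $\eta\mapsto\int(T_{\xi'}u)(\de^\eta)^p$ has a local maximum at $0$, which means that $\xi'$ is centered.
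\end{proof}

\section{Expansion of the equation and balancing conditions}

The following lemma replaces the $H^1$ estimate of the remainder used in \cite{ABE1,MM1}.

\begin{lem}\label{key}
Let $q\to p$ and let $v>0$ solve $Lv=c_n(Hv^q+f)$, where $0<H\to1$ in $L^n$. Assume that $v\to1$ in measure and $\int v\,x\,d\sigma=0$. Fix $M\ge2$ and put $d\nu:=Hv^q\mathbf 1_{\{v>M\}}d\sigma$, $\mu:=\nu(\Sn)$. Then
$$\int x\,d\nu+\int(H-1+f)\,x\,d\sigma=o\big(\mu+\|H-1\|_1+\|f\|_1\big).$$
\end{lem}

\begin{proof}
Let $w:=v-1$. Since $c_n(p-1)=n$,
\begin{equation}\label{w}
-c_n^{-1}(\Delta+n)w=Hv^q\mathbf 1_{\{v>M\}}+(H-1)+f+r,\qquad r:=Hv^q\mathbf 1_{\{v\le M\}}-H-pw .
\end{equation}
On $\{v\le M\}$ we have $r=H(v^q-1-qw)+(qH-p)w$ and $|v^q-1-qw|\le Cw^2$. On $\{v>M\}$ we have $w>1$, so $|r|\le(H+p)w$. Therefore $|r|\le g|w|$, where
$$g:=C(1+H)\min(|w|,1)+|qH-p|\to0\quad\text{in }L^n .$$
With $s:=n/(n-1)$ this gives $\|r\|_1=o(\|w\|_s)$. The Green function of $\Delta+n$ on the orthogonal complement of its kernel is $O(d^{2-n})$, and $w$ lies in this complement. So $\|w\|_s\le C\|(\Delta+n)w\|_1$. After absorbing $r$ we get $\|w\|_s\le C(\mu+\|H-1\|_1+\|f\|_1)$. It remains to multiply \eqref{w} by $x$ and integrate.
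\end{proof}

\begin{lem}\label{exp}
Let $\la\to\infty$, $\tau\to0$, and let $H$ be as in \eqref{H}. Assume either that $0<K\in C^2$ is fixed, and put $\varrho=1$, or that $K=K_0+\varrho h$ is as in Theorem \ref{exist}, with $\varrho\to0$, $h\to h_0$ in $C^2$, $a\to y_i^0$ and $\varrho\la^{n-2}\to\infty$. Then $H\to1$ in $L^n$, $\|H-1\|_1\le C(\tau+|\nabla K(a)|/\la+\varrho\la^{-2})$, and
$$\int(H-1)\,x\,d\sigma=\frac{2\nabla K(a)}{nK(a)\la}-\frac mn\Big(\tau-\frac{\Lambda(a)}{\la^2}\Big)a+o(\tau+\varrho\la^{-2}).$$
\end{lem}

\begin{proof}
Write the two factors in \eqref{H} as $1+H_1$ and $1+H_2$. The function $H_1$ is bounded and tends to $0$ in measure. Since $\pi_a(z)=\exp_a(2z+O(|z|^3))$ and $|z|^2\in L^1(d\sigma)$, Taylor's formula and dominated convergence give
$$H_1=\frac{2\nabla K(a)\cdot z}{K(a)\la}+\frac{2D^2K(a)(z,z)}{K(a)\la^2}+o_{L^1}(\varrho\la^{-2}).$$
In the second case, $K_0$ contributes only on a set $\{|z|\ge c\la\}$, whose measure is $O(\la^{-n})=o(\varrho\la^{-2})$. Next, $0\le H_2\le(1+|z|^2)^{m\tau}-1$, so dominated convergence gives $H_2=m\tau\log(1+|z|^2)+o_{L^n}(\tau)$. In particular $\|H_1H_2\|_1=o(\tau)$. The formula now follows from parity in $z$ and \eqref{mom}.
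\end{proof}

For a profile $\xi$ of a sequence of solutions, put $E:=\{u>M\al\de_\xi\}$. By \eqref{cov}, the image of $\nu$ under $\phi_\xi$ is the measure
\begin{equation}\label{nu}
\tilde\nu:=\frac1{\al S_n}\,Ku^q\,\de_\xi\,\mathbf 1_E\,d\mathrm{vol},\qquad\text{with }\ \tilde\nu(\Sn)=\mu .
\end{equation}

\begin{pro}\label{bal}
Let $0<K\in C^2$, and let $(a,\la)$ be a centered profile of a sequence of solutions. Assume that $\tilde\nu(B(a,R/\la))=o(\mu+\la^{-2})$ for every $R$. Then
$$\mu+\tau=O(\la^{-2}),\qquad \la\nabla K(a)\to0,\qquad \frac nm\mu+\tau=\frac{\Lambda(a)+o(1)}{\la^2}.$$
\end{pro}

\begin{proof}
The assumption says that $\nu$ has mass $o(\mu+\la^{-2})$ outside any fixed ball centered at $-a$. Hence $\int x\,d\nu=-\mu a+o(\mu+\la^{-2})$. By Lemmas \ref{key} and \ref{exp},
$$\frac{2\nabla K(a)}{nK(a)\la}-\frac mn\Big(\frac nm\mu+\tau-\frac{\Lambda(a)}{\la^2}\Big)a=o\Big(\mu+\tau+\frac{|\nabla K(a)|}\la+\frac1{\la^2}\Big).$$
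The two vectors on the left are orthogonal, and $\mu,\tau\ge0$. So $\mu+\tau+|\nabla K(a)|/\la=O(\la^{-2})$, and the right hand side is $o(\la^{-2})$.
\end{proof}

\section{Asymptotic behavior of blowing up solutions}

In this section $u$ is a sequence of solutions of $\NT$ with $0\le\tau\to0$. We use the classification of Caffarelli, Gidas and Spruck \cite[Section 8]{CGS}: a positive solution of $-\Delta w=w^p$ in $\R^n\setminus\{0\}$ is either radial, or extends to $\R^n$; and the positive solutions on $\R^n$ are the functions
$$w_{z_0,l}(z):=(n(n-2))^{m/2}\,l^m\,(1+l^2|z-z_0|^2)^{-m}.$$

\subsection{A pointwise bound}

The first two lemmas hold for every positive $K\in C^2$.

\begin{lem}\label{top}
Assume that $u(x_k)\to\infty$ and that $u\le2u(x_k)$ on $B(x_k,R_kr)$, where $r:=u(x_k)^{-(q-1)/2}$ and $R_k\to\infty$. Then there is a centered profile $(a,\la)$ with $\la\asymp1/r$ and $d(a,x_k)=O(r)$, for which the conclusions of Proposition \ref{bal} hold.
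\end{lem}

\begin{proof}
The functions $u(\pi_{x_k}(rz))/u(x_k)$ converge in $C^2_{loc}(\R^n)$ to a positive solution of $-\Delta w=4K(\lim x_k)w^p$, which is a multiple of some $w_{z_0,l}$. Put $a:=\pi_{x_k}(rz_0)$ and $\la:=l/r$. Since $(\al\de_\xi(a))^{q-1}=c_n\la^2/K(a)$, we get $u/(\al\de_\xi)\to1$ uniformly on $B(a,R/\la)$ for every $R$. This remains true after centering by Lemma \ref{center}. So $E$ does not meet these balls for large $k$, and Proposition \ref{bal} applies.
\end{proof}

\begin{lem}\label{point}
We have $(\max u)^\tau\le1+o(1)$ and $u\,|\nabla K|^m\le C$ on $\Sn$.
\end{lem}

\begin{proof}
We may assume that $\max u\to\infty$. Lemma \ref{top} at a maximum point gives $\tau\le C(\max u)^{1-q}$, which proves the first claim. Suppose that the maximum of $|\nabla K|u^{(q-1)/2}$, attained at $x_k$, tends to infinity. Since $|\nabla K|$ is Lipschitz, $u\le2u(x_k)$ on $B(x_k,c|\nabla K(x_k)|)$ for a small fixed $c$, and $|\nabla K(x_k)|/r\to\infty$. But Lemma \ref{top} then gives $|\nabla K(x_k)|\le|\nabla K(a)|+Cr=O(r)$, a contradiction. So $|\nabla K|^2u^{q-1}\le C$, and the second claim follows from the first.
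\end{proof}

For $\tau=0$ and Morse functions, estimates of this type go back to \cite{CL1,CL2}.

From now on $K$ satisfies $(H)$. Along a subsequence there is a set $\mathcal S$ of critical points such that $u\to\om$ in $C^2_{loc}(\Sn\setminus\mathcal S)$, and $\sup u\to\infty$ on every neighborhood of each point of $\mathcal S$. Put $\beta:=\int u$. From $c_n\beta=\int Ku^q$ we get $\beta\le C$. By Harnack's inequality, $u\le C\beta$ on compact subsets of $\Sn\setminus\mathcal S$.

Fix $y\in\mathcal S$ and apply Lemma \ref{top} at the maximum point of $u$ in a small ball around $y$. We obtain a profile $(a^*,\la^*)$ with
\begin{equation}\label{star}
\la^*d(a^*,y)\to0,\qquad \tau\le C(\la^*)^{-2},\qquad u\le C(\la^*)^m\ \text{ near }y,
\end{equation}
and $\Lambda(y)\ge0$. Hence $y\in\Ki$.

\subsection{The rates of concentration}

We use the coordinates $\pi_y(e^{-t}\vartheta)$, $(t,\vartheta)\in\R\times\mathbb S^{n-1}$, and write $\hat f:=(\cosh t)^{-m}f$. Thus $\hat\de_{y,\la}=\bar c\cosh^{-m}(t-\log\la)$, and $U:=\hat u$ solves
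$$-U_{tt}-\Delta_\vartheta U+m^2U=K_\tau U^q,\qquad K_\tau:=K(\cosh t)^{-m\tau}.$$
Let $t^*:=\log\la^*$, and let $\bar U(t)$ be the mean of $U(t,\cdot)$. For $t$ larger than a fixed constant, Lemma \ref{point}, \eqref{star} and Harnack's inequality give
\begin{equation}\label{har}
U\le C\min(1,e^{-m(t-t^*)}),\qquad U(t,\vartheta)\asymp\bar U(t).
\end{equation}
Fix $m_1<m<m_2<m_1p$. Then fix $0<\eta_0<\min(1,\frac12\bar cK(y)^{-m/2})$ so small that, in this range of $t$, $\bar U''\ge m_1^2\bar U$ wherever $\bar U\le\eta_0$. Put $\Sigma:=\{t:\bar U(t)\ge\eta_0\}$. Note that $t^*\in\Sigma$ for large $k$.

\begin{lem}\label{lim}
Let $s\in\Sigma$ with $s\to\infty$. Along a subsequence, $U(s+\cdot,\cdot)$ converges in $C^2_{loc}$ to
$$V=K(y)^{-m/2}|z|^mw_{z_0,l}(z),\qquad z=e^{-t}\vartheta,$$
for some $z_0,l$. Moreover $V\le C_1e^{-m|t|}$, with $C_1$ independent of the sequence $s$.
\end{lem}

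\begin{proof}
By \eqref{har}, $s\le t^*+C$. Since $\tau t^*\to0$, the limit $V$ is a positive solution of the equation with $q=p$ and with $K_\tau$ replaced by $K(y)$. The Pohozaev integral
$$P(t):=\int_{\mathbb S^{n-1}}\Big(\frac12\big(U_t^2-|\nabla_\vartheta U|^2-m^2U^2\big)+\frac{K_\tau U^{q+1}}{q+1}\Big)d\vartheta$$
satisfies $P(+\infty)=0$ and $(q+1)P'=\int\partial_tK_\tau\,U^{q+1}d\vartheta$. As $|\partial_tK_\tau|\le C(e^{-t}+\tau)$, \eqref{har} gives $|P(s)|\le C(e^{-s}+\tau(1+t^*))\to0$. So the Pohozaev integral of $V$ vanishes. If $V$ is independent of $\vartheta$, this forces $V=\bar cK(y)^{-m/2}\cosh^{-m}(t-\log l)$ for some $l$. Otherwise \cite{CGS} gives the stated form.

Evaluating $V\le C$ at $z=z_0$ bounds $l|z_0|$, so $V\asymp e^{-m|t-\log l|}$. Then $\bar V(0)\ge\eta_0$ bounds $|\log l|$.
\end{proof}

Choose $R_1\ge1$ with $C_1e^{-mR_1}<\eta_0$. By Lemma \ref{lim}, if two points of $\Sigma$ tend to infinity and are at distance at least $R_1$, then their distance tends to infinity. Hence there is $t_0>0$ such that, for large $k$, no two points of the compact set $\Sigma\cap[t_0,\infty)$ have their distance in $[R_1,3R_1]$. This set therefore splits into $N$ groups of diameter less than $R_1$, at mutual distances larger than $3R_1$. Let $s_1<\dots<s_N$ be maximum points of $\bar U$ on these groups. Put $\la_j:=e^{s_j}$ and $B:=\{t>t_0\}\cup\{y\}$. Then $s_N=t^*+O(1)$, and
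\begin{equation}\label{gap}
s_j\to\infty\quad\Longrightarrow\quad s_{j+1}-s_j\to\infty\ \text{ and }\ s_j-s_{j-1}\to\infty,
\end{equation}
whenever these indices exist. We are free to replace $t_0$ by a larger constant.

\begin{lem}\label{sum}
For $t\ge t_0$,
$$c\sum_je^{-m|t-s_j|}\le U\le C\Big(\beta e^{-mt}+\sum_je^{-m|t-s_j|}\Big).$$
In particular \eqref{two} holds.
\end{lem}

\begin{proof}
The function $\bar U$ is the convolution of $e^{-m|t|}$ with a positive function. So $\bar U(t)\ge\bar U(s_j)e^{-m|t-s_j|}$, and the lower bound follows because the $s_j$ are separated.

The upper bound follows from \eqref{har} on $\Sigma$ and for $t\ge\max\Sigma$. Let $(t_-,t_+)$ be a bounded component of $(t_0,\infty)\setminus\Sigma$, and put $A_\pm:=\bar U(t_\pm)\le\eta_0$. The maximum principle gives $\bar U\le\sum_\pm A_\pm e^{-m_1|t-t_\pm|}$ there. Hence
$$-\bar U''+m^2\bar U\le C\bar U^q\le C\sum_\pm A_\pm e^{-m_2|t-t_\pm|}.$$
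A second comparison gives $\bar U\le C\sum_\pm A_\pm(2e^{-m|t-t_\pm|}-e^{-m_2|t-t_\pm|})$. Finally, each $t_\pm$ is either within $R_1$ of some $s_j$, or equal to $t_0$, where $\bar U\le C\beta$.
\end{proof}

Define the interactions
$$\ep_1:=\beta\la_1^{-m},\qquad \ep_j:=(\la_{j-1}/\la_j)^m\quad(2\le j\le N),\qquad \ep_{N+1}:=0 .$$
Let $j=j_k$ be indices with $s_j\to\infty$. Lemmas \ref{lim} and \ref{center} give a centered profile $\xi=(a,\la)$, obtained from $(\pi_y(z_0/\la_j),l\la_j)$. It satisfies $\al\to K(y)^{-m/2}$ and $\de_\xi\asymp\de_{y,\la_j}$. Write $\mu=\mu^++\mu^-$, where $\mu^+:=\tilde\nu(\{t>s_j\})$.

\begin{lem}\label{mass}
If $M$ is large enough, then $\mu^+\le C\ep_{j+1}$ and $\mu^-\le C\ep_j$. If $j\ge2$, then also $\mu^-\ge c\,\ep_j$. For each $R$ and large $k$, $\tilde\nu(B(a,R/\la))\le\mu^+$.
\end{lem}

\begin{proof}
By Lemma \ref{sum}, we have in $B$
$$U\le C\big(U_-+e^{-m|t-s_j|}+U_+\big),\quad U_-:=\min(1,\ep_je^{-m(t-s_j)}),\quad U_+:=\min(1,\ep_{j+1}e^{m(t-s_j)}).$$
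Here $\ep_j,\ep_{j+1}\to0$ and $\hat\de_\xi\asymp e^{-m|t-s_j|}$. So for $M$ large,
\begin{equation}\label{onE}
U\le CU_\pm\quad\text{on }E\cap B\cap\{\pm(t-s_j)\ge0\},
\end{equation}
and $E$ eventually avoids $\{|t-s_j|\le R\}$ for each $R$. This proves the last claim.

In the cylinder, $\al S_n\tilde\nu=K_\tau U^q\hat\de_\xi\mathbf 1_E\,dt\,d\vartheta$. Moreover
$$\int_\R U_-^qe^{m(t-s_j)}dt\le C\ep_j,\qquad \int_\R U_+^qe^{-m(t-s_j)}dt\le C\ep_{j+1}.$$
Since $\int Ku^q=c_n\beta$, we also have
\begin{equation}\label{out}
\tilde\nu(\Sn\setminus B)\le C\beta\la_j^{-m}.
\end{equation}
The upper bounds follow. If $j\ge2$, then $U\ge c$ on $\{s_{j-1}\le t\le s_{j-1}+1\}$, where $\hat\de_\xi\asymp\ep_j\to0$. This strip lies in $E$ and gives the lower bound.
\end{proof}

\begin{lem}\label{casc}
We have $\ep_j\le C\la_j^{-2}$ for $2\le j\le N$. If $\la_j\to\infty$, then $\la\,d(a,y)\to0$, $\la/\la_j\to1$, \eqref{prof} holds, and
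\begin{equation}\label{balj}
\frac nm\mu^-+\tau=(\Lambda(y)+o(1))\la_j^{-2}.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $\max_{j\ge2}\ep_j\la_j^2\to\infty$, and let $j$ attain the maximum. Then $\la_j\to\infty$. If $j<N$, then $\ep_{j+1}\le(\la_j/\la_{j+1})^2\ep_j=o(\ep_j)$ by \eqref{gap}. So in all cases $\mu^+=o(\mu)$ by Lemma \ref{mass}. Proposition \ref{bal} gives $\ep_j\le C\mu\le C\la_j^{-2}$, a contradiction.

Now let $j$ be any indices with $\la_j\to\infty$. By the first part and \eqref{gap}, $\mu^+\le C\ep_{j+1}=o(\la_j^{-2})$. So Proposition \ref{bal} applies again. As $y$ is non-degenerate, it gives $\la\,d(a,y)\to0$, that is, $z_0=0$. By the choice of $s_j$, $\bar V$ is maximal at $t=0$, so $l=1$. This proves \eqref{prof} and \eqref{balj}.
\end{proof}

\subsection{Proofs of the results}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $N$ is constant or tends to infinity, and that $s_j$ converges in $[t_0,\infty]$ for each fixed $j$. There are two cases.

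\emph{Case 1: $s_j\to\infty$ for some fixed $j$.} After increasing $t_0$ we may assume that $j=1$. Suppose that $N\ge2$. Lemma \ref{casc} gives $\la_1^m\le C\la_2^{m-2}$, so $m>2$. For the first bubble we then have
$$\mu^-\le C\la_1^{-m}=o(\la_1^{-2}),\qquad \tau\le C\la_N^{-2}=o(\la_1^{-2}).$$
By \eqref{balj}, $\Lambda(y)=0$, contrary to $(H)$. Hence $N=1$. By \eqref{two}, $\om$ is bounded near $y$, and the singularity is removable. If $n\ge7$, then $\mu^-=o(\la_1^{-2})$ and \eqref{balj} gives $\tau\la_1^2\to\Lambda(y)$.

\emph{Case 2: every $s_j$ has a finite limit $s_j^\infty$.} Since $s_N\to\infty$, we have $N\to\infty$ and $\la_{N-1}\to\infty$. From $\la_{N-1}^m\le C\la_N^{m-2}$ we get $m>2$, that is, $n\ge7$. By Lemma \ref{sum}, $\hat\om\ge c$ on the disjoint strips $\{s_j^\infty\le t\le s_j^\infty+1\}$. So $\int_B\om^{p+1}=\infty$.

Let $j\to\infty$. The term \eqref{out} is $o(\ep_j)$. In $B$ we use \eqref{onE}, \eqref{prof} for the index $j-1$, and dominated convergence in the variable $t-s_{j-1}$. We obtain
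$$\frac{\mu^-}{\ep_j}\to\frac{\bar c^{\,p+1}|\mathbb S^{n-1}|}{S_n}\int_\R(\cosh t)^{-mp}(2e^t)^m\,dt=\int(1+|z|^{-2})^m\,d\sigma=\frac mn\kappa,$$
by \eqref{mom}. Now \eqref{balj} becomes \eqref{rate}.

\emph{The rates for $n=5,6$.} All points of $\mathcal S$ are in Case 1. Hence $\om$ is a $C^2$ solution on $\Sn$, positive or identically zero, and
\begin{equation}\label{glob}
u\le C\Big(\beta+\sum_{y'\in\mathcal S}\de_{y',\la_1(y')}\Big)\quad\text{on }\Sn,\qquad \int\de_{y',\la_1(y')}^q\le C\la_1(y')^{-m}.
\end{equation}
So $Ku^q\mathbf 1_E\to K\om^p$ almost everywhere and in $L^1$. On $E\cap B$ we have $u\le C$ by \eqref{onE}, and $\la^m\de_\xi\le Cd(\cdot,y)^{2-n}$. Dominated convergence, the identity $\int K\om^p\de_\xi=\int\om\de_\xi^p$ and \eqref{int} yield
\begin{equation}\label{muom}
\frac nm\mu=\frac{n}{m\al S_n}\int\om\,\de_\xi^p+o(\la^{-m})=\Big(\frac\kappa{\bar c}K(y)^{m/2}\om(y)+o(1)\Big)\la^{-m}.
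\end{equation}
If $n=6$, then $m=2$, $\kappa=30$ and $\bar c=6$, and \eqref{balj} gives the stated limit.

If $n=5$, then $m<2$ and $\mu=O(\la^{-2})$. So $\om(y)=0$, hence $\om\equiv0$ and $\beta\to0$. Let $\underline\la$ be the smallest of the rates $\la_1(y')$. From \eqref{glob}, $c_n\beta=\int Ku^q\le C(\beta^q+\underline\la^{-m})$, so $\beta\le C\underline\la^{-m}$. Thus $\mu^-\le C\underline\la^{-3}$ at every point of $\mathcal S$. At the point with the smallest rate, \eqref{balj} gives $\tau\asymp\underline\la^{-2}$. Since $\tau\le C\la_1(y')^{-2}$ for all $y'$, the rates are comparable. Therefore $\mu^-=o(\la_1^{-2})$ and $\tau\la_1^2\to\Lambda(y)$ at every $y\in\mathcal S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that i) holds at every point. Then $\om$ is bounded. By \eqref{two}, \eqref{prof} and the convergence away from $\mathcal S$,
$$Ku^q-K\om^p-\sum_{y\in\mathcal S}K(y)^{-m/2}\de_{y,\la_1(y)}^p\to0\quad\text{in }L^{(p+1)/p}.$$
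Applying $L^{-1}$ gives \eqref{H1}, and the energy is bounded.

If ii) holds at some point, then $n\ge7$, and both $\om$ and the energy are unbounded. It remains to see that the Morse index is unbounded. Let $\chi$ be a compactly supported cut-off function on $\R$. The second variation in the direction $\chi(t-s_j)u$ equals
$$\iint\Big(\chi'(t-s_j)^2U^2-(q-1)K_\tau\,\chi(t-s_j)^2U^{q+1}\Big)dt\,d\vartheta .$$
Fix $\chi$ equal to $1$ on a long interval, with $|\chi'|\le1$. By \eqref{prof} and \eqref{gap}, for large $k$ and all $j$ larger than a constant, these numbers are negative and the supports are disjoint. So the index is at least $N-C$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{energy}]
Take any sequence of solutions with $0<\tau\to0$. Up to a bounded term, $\|u\|^2=\int Ku^{q+1}$ comes from the balls $B$ where ii) holds. Cut such a ball at the midpoints between consecutive $s_j$. By Lemma \ref{sum} and \eqref{prof}, the $j$-th piece contributes a bounded amount, which tends to $S_nK(y)^{-m}$ as $j\to\infty$. Hence
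\begin{equation}\label{en}
\int_BKu^{q+1}=(1+o(1))\,N\,S_nK(y)^{-m}.
\end{equation}
By Lemma \ref{casc}, $s_j\ge\gamma s_{j-1}-C$. Since also $s_j\ge3(j-1)$, we get $s_N\ge c\gamma^N$. On the other hand $2s_N\le\log(1/\tau)+C$. Therefore $N\le\log\log(1/\tau)/\log\gamma+C$.
\end{proof}

\section{Construction of blowing up solutions}

\subsection{Finite dimensional reduction}

We consider a sequence of the following data: functions $K$ converging in $C^2$ to a positive function, numbers $0\le\tau\to0$, points $y_1,\dots,y_\ell$ converging to distinct points, and arbitrary integers $N_i\ge1$. For $I=(i,j)$ in $\mathcal I:=\{(i,j):1\le i\le\ell,\ 1\le j\le N_i\}$, we take $\xi_I=(a_I,\la_I)$ with
\begin{equation}\label{conf}
a_I=\pi_{y_i}(\zeta_I/\la_I),\quad|\zeta_I|\le1,\quad \min_i\la_{i1}\to\infty,\quad \min_{i,j}\frac{\la_{i,j+1}}{\la_{ij}}\to\infty,\quad \tau\max_I\log\la_I\to0 .
\end{equation}
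We write $\de_I,\phi_I,T_I,\al_I$ for the associated objects, and set
$$W_I:=\al_I\de_I,\qquad Z_I:=\de_I\,\phi_I^{-1}.$$
Thus $Z_I$ is $\R^{n+1}$-valued, $T_IZ_I=x$ and $LZ_I=p\de_I^{p-1}Z_I$.

For Theorem \ref{six}, where $K$ is fixed, we add an index $0$, with $W_0:=\om$, $\la_0:=1$, $\de_0:=\bar c$ and $\phi_0:=\mathrm{id}$. Let $\mathcal I'$ be $\mathcal I\cup\{0\}$ in that case and $\mathcal I$ otherwise. Put
$$W:=\sum_{I\in\mathcal I'}W_I,\qquad \|\varphi\|_W:=\sup\frac{|\varphi|}W,\qquad \ep_{IJ}:=\frac1{S_n}\int\de_I^p\de_J,\qquad \ep_I:=\sum_{J\ne I}\ep_{IJ}.$$
Note that $W^\tau\to1$ uniformly and $\al_I^{p-1}K(a_I)\to1$. The indices and parameters may be chosen arbitrarily along the sequence. Therefore every $o(1)$ below is uniform with respect to them and to the $N_i$.

\begin{pro}\label{red}
For large $k$ there are $u=W+\varphi$ and $b_I\in\R^{n+1}$, $I\in\mathcal I$, depending continuously on the parameters $\xi_J$, such that $\|\varphi\|_W+\max|b_I|\to0$ and
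\begin{equation}\label{proj}
Lu=Ku^q+p\sum_{J\in\mathcal I}\de_J^{p-1}\,b_J\cdot Z_J,\qquad \int(T_Iu)\,x\,d\sigma=0\quad(I\in\mathcal I).
\end{equation}
\end{pro}

\begin{proof}
Give $C^0(\Sn)\times(\R^{n+1})^{\mathcal I}$ the norm $\|\varphi\|_W+\max|b_I|$. For $\|\varphi\|_W\le\frac12$ and $u=W+\varphi$, define
$$\Phi(\varphi,b):=\Big(u-L^{-1}(Ku^q)-\sum_Jb_J\cdot Z_J,\ \Big(\int(T_Iu)\,x\,d\sigma\Big)_{I\in\mathcal I}\Big).$$

The first component of $\Phi(0)$ is $L^{-1}(W^pg)$, where $g:=W^{-p}(LW-KW^q)$ is bounded. By Lemma \ref{fam} ii), $g\circ\phi_I\to0$ in measure for each $I\in\mathcal I'$. So this component tends to zero by Lemma \ref{fam} iii). The second component is $O(\max\ep_I)$. Hence $\Phi(0)\to0$. Lemma \ref{fam} iii) also gives $\|\Phi'(\varphi,b)-\Phi'(0)\|\le C\|\varphi\|_W$.

We claim that $\Phi'(0)$ has a uniformly bounded inverse. It is a compact perturbation of the identity, so it suffices to exclude a sequence $(\varphi,b)$ of norm one with $\Phi'(0)(\varphi,b)\to0$.

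Take $I\in\mathcal I$ and put $\psi:=T_I\varphi$. By Lemma \ref{fam} ii), $\psi$ is bounded in $L^p$, and $(KW^{q-1}\de_I^{1-p})\circ\phi_I\to1$ in $L^{p/(p-1)}$. The terms $T_I(b_J\cdot Z_J)$ with $J\ne I$ have total $L^1$ norm at most $\ep_I$. So \eqref{cov} gives
$$(1-pc_nL^{-1})\psi=b_I\cdot x+o_{L^1}(1),\qquad \int\psi\,x\,d\sigma\to0 .$$
The operator $1-pc_nL^{-1}$ is Fredholm on $L^1$. Its kernel is spanned by the components of $x$, and its range is orthogonal to them. Hence $b_I\to0$ and $\psi\to0$ in $L^1$. For $I=0$ we find in the same way that $\psi-pL^{-1}(K\om^{p-1}\psi)\to0$ in $L^1$. So again $\psi\to0$ in $L^1$, because $\om$ is non-degenerate.

It follows that the bounded functions $(\varphi/W)\circ\phi_I$ tend to zero in $L^n$, uniformly in $I\in\mathcal I'$. By Lemma \ref{fam} iii), $\|L^{-1}(KW^{q-1}\varphi)\|_W\to0$. The equation then gives $\|\varphi\|_W\to0$, a contradiction. This proves the claim.

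By the contraction principle, $\Phi$ has a unique zero in a ball of fixed small radius. This zero has norm $O(\|\Phi(0)\|)$ and depends continuously on the parameters.
\end{proof}

If all the $b_I$ vanish, then $u$ solves $\NT$. To compute $b_I$, for $I=(i,j)$, let $\mathcal A_I:=\{(i,j'):j'>j\}$ be the set of indices above $I$, and put
$$\mu_I:=\frac1{\al_IS_n}\sum_{J\in\mathcal I'\setminus(\mathcal A_I\cup\{I\})}\int W_J\,\de_I^p .$$

\begin{pro}\label{mult}
Assume the hypotheses of Lemma \ref{exp} at $\xi_I$. Assume also that $\tau+\ep_I+|\nabla K(a_I)|/\la_I=O(\varrho\la_I^{-2})$ and $\sum_{J\in\mathcal A_I}\ep_{IJ}=o(\varrho\la_I^{-2})$. Then
$$\frac{np}{m(n+1)\al_I}\,b_I=\Big(\frac nm\mu_I+\tau-\frac{\Lambda(a_I)}{\la_I^2}\Big)a_I-\frac{2\nabla K(a_I)}{mK(a_I)\la_I}+o(\varrho\la_I^{-2}).$$
\end{pro}

\begin{proof}
By \eqref{proj}, $v:=\al_I^{-1}T_Iu$ satisfies the hypotheses of Lemma \ref{key}, with $f=p\al_I^{-1}b_I\cdot x+o_{L^1}(\ep_I)$. We take $M=2$, so that $E=\{u>2W_I\}$.

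On $E$ we have $u\le C(W-W_I)$. By Lemma \ref{fam} i) and ii),
$$Ku^q\mathbf 1_E=(1+g)\sum_{J\ne I}LW_J,$$
where $g$ is bounded and $g\circ\phi_J\to0$ in measure for $J\ne I$. H\"older's inequality and \eqref{Ls} give
$$\int|g|\,\de_J^p\de_I\le C\|g\circ\phi_J\|_n\,\ep_{IJ}=o(\ep_{IJ}).$$
So, up to a total mass $o(\ep_I)$, the measure \eqref{nu} is the sum over $J\ne I$ of the measures $(\al_IS_n)^{-1}(LW_J)\,\de_I\,d\mathrm{vol}$. Those with $J\in\mathcal A_I$ have total mass $o(\varrho\la_I^{-2})$. The others have total mass $\mu_I$. For these, $\de_J/\de_I\to0$ uniformly on $B(a_I,R/\la_I)$, so the integral of $\de_J^p\de_I$ over this ball is $o(\int\de_J\de_I^p)$. Hence
$$\int x\,d\nu=-\mu_Ia_I+o(\varrho\la_I^{-2}),\qquad \mu=O(\varrho\la_I^{-2}).$$
We conclude by Lemmas \ref{key} and \ref{exp}, using $\int(b\cdot x)\,x\,d\sigma=b/(n+1)$ and absorbing the error $o(|b_I|)$.
\end{proof}

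\subsection{The reduced problem}

\begin{proof}[Proof of Theorem \ref{exist}]
It suffices to take arbitrary sequences $\varrho\to0$, $h\to h_0$, $N_i$ and admissible $\tau$, and to find a solution for large $k$. Put
$$\theta:=\frac1\gamma=1-\frac2m\in(0,1),\qquad \Lambda_i:=-\frac{2\Delta h(y_i)}{m^2K_0(y_i)}>0 .$$
We parametrize the rates by real numbers $r_{ij}$, through
\begin{equation}\label{par}
\la_{i1}=\varrho^{-1/(n-4)}e^{-r_{i1}/m},\qquad \kappa\Big(\frac{\la_{i,j-1}}{\la_{ij}}\Big)^m=e^{r_{ij}}\frac{\varrho\Lambda_i}{\la_{ij}^2}\quad(j\ge2).
\end{equation}
Since $m>2$, this determines the $\la_{ij}$ inductively. The parameters range over the box
$$\Omega:=\{|r_{i1}|\le R_0,\quad |r_{ij}|\le1\ \ (j\ge2),\quad |\zeta_I|\le\zeta_0\},$$
where $(1+\zeta_0^2)^m=2$ and $R_0$ is a large constant chosen below.

By \eqref{par}, $(\la_{ij}/\la_{i,j-1})^{m-2}\ge c\la_{i,j-1}^2/\varrho\to\infty$. Also $\log\la_{ij}\le C(n)\gamma^j\log(1/\varrho)$ for small $\varrho$. With $C_*:=2C(n)+2$ we get $\tau\la_I^2\le\varrho^2$ for all $I$. So \eqref{conf} holds, $\tau=o(\varrho\la_I^{-2})$, and $\varrho\la_I^{n-2}\to\infty$.

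We compute the interactions of $I=(i,j)$ from \eqref{int} and \eqref{D}. Those with $\mathcal A_I$ add up to $O(\varrho\la_{i,j+1}^{-2})=o(\varrho\la_I^{-2})$. If $j\ge2$, then up to a factor $1+o(1)$ the sum defining $\mu_I$ reduces to the term $(i,j-1)$. If $j=1$, it reduces to the terms $(i',1)$ with $i'\ne i$. We obtain $\frac nm\mu_I=(Q_I+o(1))\varrho\Lambda_i\la_I^{-2}$, where
$$Q_{ij}:=\frac{e^{r_{ij}}}{(1+|\zeta_{i,j-1}|^2)^m}\quad(j\ge2),\qquad Q_{i1}:=e^{\theta r_{i1}}\sum_{i'\ne i}G_{ii'}e^{r_{i'1}},$$
$$G_{ii'}:=\frac\kappa{\Lambda_i}\Big(\frac{K_0(y_i)}{K_0(y_{i'})}\Big)^{m/2}\Big(\frac{1-\cos d(y_i,y_{i'})}2\Big)^{-m}.$$
Furthermore $\la_I\nabla K(a_I)=\varrho\,(2D^2h(y_i)\zeta_I+o(1))$ and $\Lambda(a_I)=\varrho(\Lambda_i+o(1))$. By Proposition \ref{mult}, a positive multiple of $b_I$ equals $F_I+o(1)$, where
$$F_I:=(Q_I-1)\,y_i-\mathsf M_i\zeta_I,\qquad \mathsf M_i:=\frac{4D^2h(y_i)}{mK_0(y_i)\Lambda_i}.$$
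The two terms of $F_I$ are orthogonal, and $\mathsf M_i$ is uniformly invertible on $T_{y_i}\Sn$. It remains to show that $\max_I|F_I|\ge c>0$ on $\partial\Omega$, with $c$ independent of the $N_i$, and that $F$ has non-zero degree.

Write $r_i:=r_{i1}$. Then $\log Q_{i1}=\mathcal T_i(r)+O(1)$ on $\R^\ell$, where
$$\mathcal T_i(r):=\theta r_i+\max_{i'\ne i}r_{i'} .$$
Suppose that $\mathcal T(r)=0$, and let $r_i\ge r_{i'}$ be the two largest entries of $r$. Then $\theta r_i+r_{i'}=r_i+\theta r_{i'}=0$, so $r_i=r_{i'}=0$, and then $r=0$. By homogeneity, $|\mathcal T(r)|\ge c|r|$. Hence, for $R_0$ large, $\max_i|\log Q_{i1}|\ge1$ on the boundary of $[-R_0,R_0]^\ell$, and $(Q_{i1}-1)_i$ has the same degree as $\mathcal T$.

To find this degree, solve $\mathcal T(r)=w$ for a vector $w$ with distinct entries. If $r_i$ is the largest entry of $r$ and $r_{i'}$ the second largest, the system reads
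$$\theta r_i+r_{i'}=w_i,\qquad \theta r_{i''}+r_i=w_{i''}\quad(i''\ne i).$$
Its solution satisfies $(1-\theta)(r_i-r_{i'})=w_{i'}-w_i$ and $\theta(r_{i'}-r_{i''})=w_{i'}-w_{i''}$ for $i''\ne i$. So it has the required ordering exactly when $w_{i'}$ is the largest entry of $w$. Thus there are $\ell-1$ solutions, one for each $i\ne i'$. Each has Jacobian $(\theta^2-1)\theta^{\ell-2}<0$, and therefore $\deg\mathcal T=1-\ell$.

On the other faces of $\Omega$, either $|\zeta_I|=\zeta_0$ for some $I$, or $r_{ij}=\pm1$ for some $j\ge2$, in which case $Q_{ij}\ge e/2$ or $Q_{ij}\le1/e$. This gives the lower bound on $\partial\Omega$. The bound persists when $|\zeta_{i,j-1}|^2$ is replaced by $s|\zeta_{i,j-1}|^2$ in $Q_{ij}$, for $0\le s\le1$. At $s=0$ the map is a product, so $\deg F=\pm(\ell-1)\ne0$.

Hence all the $b_I$ vanish at some point of $\Omega$. The corresponding solution satisfies $u\asymp W\asymp\sum\de_{y_i,\la_{ij}}$. By Lemma \ref{fam} i), $\|u\|^2\asymp\int W^{p+1}\asymp\sum N_i$.
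\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
A positive $C^1$ function has at least two critical points. By cutting off and mollifying, it can be approximated in $C^1$ by a smooth $K_0$ which is constant near these two points. Let $h_0$ have non-degenerate maxima there. For each small $\varrho$, the functions $K_0+\varrho h$ of Theorem \ref{exist} form an open subset of $C^2$. Apply that theorem with $\tau=0$ and $N_1\to\infty$. Finally, $(H)$ is a dense condition in $C^2$.
\end{proof}

\begin{proof}[Proof of the equality in Theorem \ref{energy}]
Apply Theorem \ref{exist} with $K_0=1$, $h_0=h$ and $\{y_1,\dots,y_\ell\}=\Ki$. For each small $\tau>0$, take all the $N_i$ equal to the largest admissible integer, which is $\log\log(1/\tau)/\log\gamma+O(1)$. Now apply Theorem \ref{main} to any sequence of these solutions with $\tau\to0$. Evaluating \eqref{two} where $d(x,y_i)=1/\la_{ij}$ shows that every large $\la_{ij}$ is comparable to one of the rates of Theorem \ref{main} at $y_i$. Since $\la_{i,j+1}/\la_{ij}\to\infty$ as $j\to\infty$, we get $N_k(y_i)\ge N_i-C$. We conclude by \eqref{en}.
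\end{proof}

\begin{proof}[Proof of Theorem \ref{six}]
Take $N_i=1$, $W_0=\om$, $\varrho=1$, and put $\Lambda_i':=\Lambda(y_i)-5K(y_i)\om(y_i)>0$. Let $\tau\la_i^2=e^{r_i}\Lambda_i'$, with $|r_i|\le1$ and $|\zeta_i|\le1$. The interaction of two bubbles is $O(\tau^2)$. As in \eqref{muom}, $\frac nm\mu_i=(5K(y_i)\om(y_i)+o(1))\la_i^{-2}$. By Proposition \ref{mult}, a positive multiple of $b_i$ equals
$$\Lambda_i'(e^{r_i}-1)\,y_i-\frac{2D^2K(y_i)\zeta_i}{K(y_i)}+o(1).$$
This map has degree $\pm1$. So $\NT$ has a solution $u=(1+o(1))\big(\om+\sum_i\al_i\de_{a_i,\la_i}\big)$.
\end{proof}

\section{Appendix}

\begin{lem}
In the coordinates $x=\pi_a(z)$,
\begin{equation}\label{mom}
\begin{aligned}
&\int\frac{|z|^2}{1+|z|^2}\,d\sigma=\frac12, &&\int|z|^2\,(x\cdot a)\,d\sigma=-\frac1m,\\
&\int\log(1+|z|^2)\,(x\cdot a)\,d\sigma=-\frac1n,\qquad &&\int(1+|z|^{-2})^m\,d\sigma=\frac mn\kappa .
\end{aligned}
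\end{equation}
\end{lem}

\begin{proof}
Under $d\sigma$, the variable $X:=|z|^2/(1+|z|^2)=(1-x\cdot a)/2$ has a density proportional to $(X(1-X))^m$ on $(0,1)$. The first, second and fourth formulas are Beta integrals. For the third, write $x\cdot a=-\Delta(x\cdot a)/n$ and integrate by parts to get $-\frac1n\int(1-x\cdot a)\,d\sigma$.
\end{proof}

The asymptotics in the next lemma are classical, see \cite{Ba}.

\begin{lem}
For two bubbles $\de_I,\de_J$ with $\la_I,\la_J\ge1$, set
\begin{equation}\label{D}
D_{IJ}:=\frac{\la_I}{\la_J}+\frac{\la_J}{\la_I}+\frac12\Big(\la_I-\frac1{\la_I}\Big)\Big(\la_J-\frac1{\la_J}\Big)(1-\cos d(a_I,a_J)).
\end{equation}
Then $\ep_{IJ}=\ep_{JI}=\|T_I\de_J\|_1=\|T_I\de_J\|_p^p$, and
\begin{equation}\label{int}
\ep_{IJ}=\Big(\frac mn\kappa+o(1)\Big)D_{IJ}^{-m}\quad\text{as }D_{IJ}\to\infty,
\end{equation}
\begin{equation}\label{Ls}
\|T_I\de_J\|_{n/(n-1)}\le C\ep_{IJ}.
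\end{equation}
\end{lem}

\begin{proof}
The identities follow from \eqref{cov} and the symmetry of $L$. In the notation of Lemma \ref{center}, $\de_{a,\la}=\de^\eta$ with $\eta=\sinh(\log\la)\,a$. Conformal maps act on the vectors $(\eta,\sqrt{1+|\eta|^2})$ by Lorentz transformations. Up to sign, $D_{IJ}/2$ is the Lorentz product of the two vectors. Hence $\bar c\,T_I\de_J=\de_{a',\la'}$ with $\la'+1/\la'=D_{IJ}$. As $\la'\to\infty$, $(\la')^m\de_{a',\la'}/\bar c$ increases to $(1+|z|^{-2})^m$, and \eqref{mom} gives \eqref{int}. Finally, a bubble $\de$ satisfies $\|\de\|_{n/(n-1)}\le C\|L\de\|_1=Cc_n\|\de\|_1$, because $L\de>0$.
\end{proof}

\begin{lem}\label{fam}
Under \eqref{conf}, the following hold uniformly in the $N_i$.
\begin{enumerate}
\item[i)] For any subset of $\mathcal I'$, $\sum_J\de_J\le C\max_J\de_J$. Hence $(\sum_J\de_J)^t\asymp\sum_J\de_J^t$ for each fixed $t\ge1$.
\item[ii)] $\max_I\ep_I\to0$. For $I\in\mathcal I'$, we have $T_I(W-W_I)\to0$ in $L^p$ and $(\de_I^{-p}L(W-W_I))\circ\phi_I\to0$ in $L^1$.
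\item[iii)] For bounded $g$, $\|L^{-1}(W^pg)\|_W\le C\max_{I\in\mathcal I'}\|g\circ\phi_I\|_n$.
\end{enumerate}
\end{lem}

\begin{proof}
In cylindrical coordinates at $y_i$ we have $\hat\de_{ij}\asymp e^{-m|t-\log\la_{ij}|}$. So the sum over each tower is dominated by two geometric series, and i) follows since $\ell$ is fixed.

By \eqref{int}, $\ep_{IJ}\asymp\min(\la_I/\la_J,\la_J/\la_I)^m$ within a tower, and $\ep_{IJ}\asymp(\la_I\la_J)^{-m}$ otherwise. Summing gives $\max\ep_I\to0$. By i), both $\|T_I(W-W_I)\|_p^p$ and the $L^1$ norm in ii) are at most $C\ep_I$.

For iii), use $W^p\le C\sum\de_I^p$. By \eqref{cov},
$$T_IL^{-1}(\de_I^p|g|)=c_nL^{-1}(|g|\circ\phi_I)\le C\|g\circ\phi_I\|_n .$$
Hence $|L^{-1}(W^pg)|\le C\sum_I\|g\circ\phi_I\|_n\,\de_I$, which proves the claim.
\end{proof}

\end{document}
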